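\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exc}{\operatorname{Exc}}

\begin{document}

\title[Gyroscopes and sub-Riemannian geodesics]{Gyroscopes and the regularity of sub-Riemannian geodesics in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal regularity of length minimizers in smooth three-dimensional sub-Riemannian manifolds: {\it the velocity is H\"older continuous with exponent $1/3$, and in general with no larger exponent}. Even its continuity was known only under extra hypotheses, such as analyticity or step at most four. The proof treats the curvature of the distribution as a magnetic field, as one does for a disk spinning on a surface. It also shows that minimizers are of class $C^1$, in any dimension, for all distributions of corank one and all abelian connections.
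\end{abstract}

\maketitle

\section{Introduction}

A disk which slides tangentially around a loop on a surface, without spinning about its axle, comes back turned by the integral of the Gaussian curvature $K$ over the enclosed region. What is the shortest route that delivers the disk to a given place at a given angle? The Lagrange multiplier of this problem is a spin, and Cox and Levi \cite{CL} showed that spin acts on the center of the disk like a charge in the magnetic field $K$. The critical routes therefore have geodesic curvature proportional to $K$, and are smooth. There is also a case of ``infinite spin," in which the route stays in the set $\{K=0\}$, where the force vanishes. Such curves are called abnormal. Montgomery \cite{M94}, to whom the magnetic picture of these problems is due, discovered that abnormal curves can be shortest.

How regular must a shortest curve be? This is one of the basic problems of sub-Riemannian geometry \cite[Chapter 10]{M02}. Minimizers have no corners \cite{LM,HL}, but they need not be smooth. There are minimizers in $\R^3$ which are $C^2$ and not $C^3$ \cite{CJM,RSS}, and minimizers in $\R^4$ whose velocity is H\"older but not differentiable \cite{CLN}. Continuity of the velocity has been proved for rank two and step at most four \cite{BCJ}, for analytic structures in dimension three \cite{BFPR}, and for analytic equiregular metabelian structures of rank two \cite{LPS}. The last two results rest on the structure of analytic sets, and give no universal exponent. For smooth structures the $C^1$ question has remained open even in dimension three, the first dimension in which it arises.

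\vskip 0.1in
\noindent{\bf Our main result} settles the problem in this dimension. Every minimizer $\gamma$ satisfies
\begin{equation}\label{eq:main}
 |\dot\gamma(t)-\dot\gamma(t')|\le C|t-t'|^{1/3},
\end{equation}
and the exponent cannot be improved. The mechanism is as follows. Replacing a short arc by its chord saves length, but spoils the final angle by the flux of the curvature between the two. Along an abnormal arc the Lorentz force does no virtual work, and this kills the leading term of the flux. The angle is then so cheap to repair that the arc must have been nearly straight.

The precise statements are in Section \ref{sec:results}. We obtain a first H\"older exponent in Section \ref{sec:first} and raise it to $1/3$ in Section \ref{sec:sharp}. Section \ref{sec:heuristic} explains this number informally, and Section \ref{sec:example} proves that it is optimal.

\begin{rem}
Cutting a curve and then correcting its endpoint is the method of Leonardi--Monti \cite{LM} and Hakavuori--Le Donne \cite{HL}. Monti, Pigati and Vittone \cite{MPV} combined it with the excess used below, and Monti and Socionovo \cite{MS} applied it to spirals. The rescaling in Section \ref{sec:sharp} is in the spirit of Simon \cite{S}. Our treatment of backward motion in Section \ref{sec:example} adapts an estimate of Liu and Sussmann \cite{LS}, which is also used in \cite{CJM,RSS}.
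\end{rem}

\section{Results}\label{sec:results}

A sub-Riemannian manifold is a manifold $M$ with a bracket-generating distribution $D$ of constant rank and a metric on $D$, all of class $C^\infty$. The {\it step} at a point is the least $s$ such that the brackets of length at most $s$ of sections of $D$ span the tangent space. A {\it minimizer} is a horizontal curve $\gamma:[0,T]\to M$, parametrized by arclength, which is shortest among the horizontal curves with the same endpoints.

\subsection{Dimension three}

\begin{theorem}\label{thm:three}
If $\dim M=3$, then every minimizer is of class $C^{1,1/3}$ on $[0,T]$.
\end{theorem}

\begin{theorem}\label{thm:example}
There is a function $A\in C^\infty(\R^2)$ such that the distribution $dz=A(x,y)\,dx$ on $\R^3$ has step at most five and, with the metric $dx^2+dy^2$, has the following property. Some minimizer fails to be $C^{1,\alpha}$, for every $\alpha>1/3$, in every neighborhood of one of its interior points.
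\end{theorem}

\subsection{Higher dimensions}
In suitable local coordinates $(x,z)\in\R^r\times\R^k$, any distribution of corank $k$ is given by
\begin{equation}\label{eq:connection}
 dz=A(x,z)\,dx .
\end{equation}
We call $D$ an {\it abelian connection} if, near each point, the coordinates can be chosen so that $A$ is independent of $z$. The metric may still depend on $z$. One can think of $k$ gyroscopes carried by the same moving point. This class contains the analytic equiregular metabelian distributions \cite{LPS}.

\begin{theorem}\label{thm:general}
Let $D$ have corank one, or be an abelian connection of any rank and corank. Then every minimizer is of class $C^{1,1/(2s)}$ on $[0,T]$, where $s$ is the largest step along it.
\end{theorem}

We make no claim about other distributions, nor about the optimality of the exponent $1/(2s)$.

\subsection{An application to the disk}
The non-spinning motions of the disk are the horizontal curves of a plane field on the unit tangent bundle of the surface. Its curvature form is, up to sign, $K$ times the area form \cite[Lemma 2]{CL}, so it is bracket-generating if $K$ has no zero of infinite order. On any such surface, the shortest routes considered in the introduction satisfy \eqref{eq:main}.

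\section{Regularity of the velocity: a first exponent}\label{sec:first}

In this section we prove Theorem \ref{thm:general}. We use three standard facts.

\begin{enumerate}
\item[(a)] A minimizer is smooth or abnormal. If $D=\ker\omega$ for a one-form $\omega$, an abnormal curve satisfies, for almost every time,
\begin{equation}\label{eq:noforce}
 d\omega(\dot\gamma,V)=0\quad\text{for all }V\in D .
\end{equation}
See \cite{M02}. Equation \eqref{eq:noforce} says that the Lorentz force vanishes.
\item[(b)] Locally uniformly, the flow for a short time $u$ of a bracket of length at most $j$ moves points by a sub-Riemannian distance at most $C|u|^{1/j}$. In particular, if the step at $q$ is $j$, then $d(q,q')\le C|q-q'|^{1/j}$ for $q'$ near $q$ \cite{NSW}.
\item[(c)] If $0<\alpha\le1$ and $\int_J|w-w_J|^2\le C|J|^{1+2\alpha}$ for all short intervals $J\subset[0,T]$, where $w_J$ is the mean of $w$ over $J$, then $w\in C^{0,\alpha}[0,T]$ \cite{Ca}.
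\end{enumerate}

Since subarcs of minimizers are minimizers, we may assume that $\gamma=(x,z)$ lies well inside a chart in which \eqref{eq:connection} holds. For a short interval $J=[t,t+\ell]$, let $v$ be the mean of $\dot x$ over $J$, and set
\[
 \Exc(J)=\int_J|\dot x-v|^2\,dt .
\]
Lift the chord from $x(t)$ to $x(t+\ell)$ horizontally, starting at $\gamma(t)$. The lift ends at $\gamma(t+\ell)+(0,\delta_J)$, and we call $\delta_J$ the {\it gap}. Clearly $\delta_J=O(\ell^2)$. Here and below, constants are independent of $J$.

Let $|\cdot|_0$ be the metric frozen at $\gamma(t)$. The lifted chord has length $\ell|v|_0+O(\ell^2)$, while
\[
 \int_J|\dot x-v|_0^2\,dt=\ell(1-|v|_0^2)+O(\ell^2)\le2\ell(1-|v|_0)+O(\ell^2).
\]
Hence
\begin{equation}\label{eq:saving}
 \text{the length saved by the chord is at least }\ c\Exc(J)-C\ell^2 .
\end{equation}

\begin{lemma}\label{lem:cut}
Let $k=1$, and let $\nu$ be the least step along the minimizer $\gamma$. Then
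\[
 \Exc(J)\le C\big(\ell^2+|\delta_J|^{1/\nu}\big).
\]
\end{lemma}

\begin{proof}
The set of times at which the step equals $\nu$ is relatively open. Fix two such times; a short $J$ misses one of them, say $t_1$.

Suppose $t_1$ comes after $J$. Continue the lifted chord by lifting the old projection $x(\cdot)$ until time $t_1$. By Gronwall's inequality this curve stays within $C|\delta_J|$ of $\gamma$, so this part of the length changes by $O(|\delta_J|)$. By (b) we can now join $\gamma(t_1)$ at the cost $C|\delta_J|^{1/\nu}$, and then follow $\gamma$. Minimality and \eqref{eq:saving} give the result. If $t_1$ comes before $J$, lift backwards from $\gamma(t+\ell)$ instead.
\end{proof}

For an arbitrary curve the gap is $O(\ell^\nu)$, and Lemma \ref{lem:cut} gives nothing. The absence of force gains one power.

\begin{lemma}\label{lem:flux}
Let $k=1$, and let $\gamma$ be a Lipschitz horizontal curve satisfying \eqref{eq:noforce}, along which the step is at least $\nu\ge2$. Then $|\delta_J|\le C\ell^{\nu+1}$.
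\end{lemma}

\begin{proof}
Move $\gamma(t)$ to the origin. Change the vertical coordinate so that $(x,z)$ denotes the end of the lift of the segment $[0,x]$ which starts at height $z$. This change is smooth, uniformly in $t$. The radial field $R=x\cdot\p_x$ is now horizontal, that is, $A(x,z)x=0$. The lifted chord stays in $\{z=0\}$, so we must estimate $z(t+\ell)$.

We first show that
\begin{equation}\label{eq:order}
 A(x,0)=O(|x|^{\nu-1}).
\end{equation}
Let $A^{(d)}$ be the lowest nonzero Taylor term of the one-form $A(x,0)\,dx$, if there is one, with coefficients of degree $d\ge1$. Since $i_RdA^{(d)}=(d+1)A^{(d)}$, we have $dA^{(d)}\ne0$. For $X_i=\p_i+A_i\p_z$,
\[
 [X_i,X_j]=(X_iA_j-X_jA_i)\p_z,\qquad [X_i,\phi\,\p_z]=(X_i\phi-\phi\,\p_zA_i)\p_z .
\]
On $\{z=0\}$ the first coefficient begins with $(dA^{(d)})_{ij}$, in degree $d-1$, and each further bracket with $X_i$ acts on the leading term as $\p_i$. So some bracket of length $d+1$ is vertical and nonzero at the origin. Thus $d+1\ge\nu$, which proves \eqref{eq:order}.

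By \eqref{eq:order} and Gronwall's inequality, $z=O(\ell^\nu)$ on $J$. Now take $\omega=dz-A\,dx$ and $V=R$ in \eqref{eq:noforce}. Since $i_Rd\omega=\mathcal L_R\omega$, we get
\[
 (A+x\cdot\nabla_xA)\,\dot x=0 .
\]
By \eqref{eq:order} and Euler's identity, $x\cdot\nabla_xA=(\nu-1)A+O(|x|^\nu+|z|)$. Therefore $\nu\dot z=\nu A\dot x=O(\ell^\nu)$, and integration over $J$ finishes the proof.
\end{proof}

\subsection*{Corank one}
By (a) we may assume \eqref{eq:noforce}. The two lemmas give $\Exc(J)\le C\ell^{1+1/\nu}$ with $\nu\le s$. By (c), $\dot x\in C^{0,1/(2s)}$, and the same follows for $\dot z=A\dot x$.

\subsection*{Abelian connections}
Let $B=d(A\,dx)$, a two-form with values in $\R^k$. Let $F_1$ be the space of vectors $\int B(V,\dot x)\,dt$, where $V\in C_c^\infty((0,T),\R^r)$. For $j\ge2$ let $F_j$ be spanned by the values along $x(\cdot)$ of the derivatives of order at most $j-2$ of the coefficients of $B$. These are the values of the brackets of lengths $2,\dots,j$, so
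\[
 F_1\subset F_2\subset\dots\subset F_s=\R^k .
\]
If a nonzero covector $\lambda$ annihilates $F_j$, then Lemma \ref{lem:flux} applies, with $\nu=j+1$, to the curve $(x,\lambda z)$ and the connection $\lambda A$. Hence
\begin{equation}\label{eq:graded}
 \operatorname{dist}(\delta_J,F_j)\le C\ell^{j+2},\qquad j\ge1 .
\end{equation}

Fix $t_0\in[0,T]$. Choose finitely many times $t_n$ at which the brackets already span all the $F_j$, $j\ge2$, and fields $V_i$ which give a basis of $F_1$. These conditions survive small changes of the $t_n$, and small changes of the $V_i$ in $L^1$. So we may assume that $t_n\ne t_0$, and that the $V_i$ vanish near $t_0$ and near each $t_n$. It is enough to treat intervals $J$ close to $t_0$.

After inserting the chord, replace $x$ by $x+V$, where $V=\sum a_iV_i$. This changes the final value of $z$ by the flux
\[
 \Psi(a)=\int_0^1\!\!\int_0^T B_{x+\theta V}(V,\dot x+\theta\dot V)\,dt\,d\theta .
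\]
The map $\Psi$ is smooth, and $d\Psi(0)$ is an isomorphism onto $F_1$. For $j\ge2$, the form $B$ vanishes modulo $F_j$ to order $j-1$ along $x(\cdot)$. Thus $\operatorname{dist}(\Psi(a),F_j)=O(|a|^{\max(j,2)})$ for all $j\ge1$.

By the inverse function theorem we can choose $a=O(\ell^2)$ so that $\delta'=\delta_J+\Psi(a)$ is orthogonal to $F_1$. Then $\delta'$ still satisfies \eqref{eq:graded}, and so
\[
 \delta'=\delta_2+\dots+\delta_s,\qquad \delta_j\in F_j,\qquad|\delta_j|\le C\ell^{j+1}.
\]
The brackets of length at least two are vertical and independent of $z$, so their flows translate the fibers. By (b), we can cancel $\delta_j$ by inserting loops at the times $t_n$, of total length at most $C\ell^{(j+1)/j}$. The variation $V$ and the vertical translations change the remaining length by $O(\ell^2)$. By \eqref{eq:saving}, $\Exc(J)\le C\ell^{1+1/s}$, and (c) completes the proof of Theorem \ref{thm:general}. \qed

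\section{Regularity of the velocity: the exponent $1/3$}\label{sec:sharp}

We now prove Theorem \ref{thm:three}. We may assume that $D$ has rank two and that $\gamma$ is a short abnormal arc. Write the coordinates as $(x,y,z)$. By Theorem \ref{thm:general} we may also assume that the projection of $\gamma$ is a graph $y=f(x)$ over a compact interval, with $|f'|\le1/2$ and $f\in C^{1,\alpha}$ for some $\alpha\in(0,1/3)$. It suffices to show that $f'\in C^{0,1/3}$.

By \eqref{eq:noforce}, $d\omega$ vanishes on $D$ along $\gamma$. So the least step along $\gamma$ is $m+2$ for some $m\ge1$.

\subsection*{Rescaling the curve}
Suppose $f'\notin C^{0,1/3}$. Then
\[
 M_\theta=\sup_{a<b}\frac{|f'(b)-f'(a)|}{(b-a)^{1/3}+\theta(b-a)^\alpha}
\]
is finite for $\theta>0$ and tends to infinity as $\theta\to0$. Choose $a<b$ for which the quotient exceeds $M_\theta/2$, and put $\ell=b-a$ and $h=\ell\,|f'(b)-f'(a)|$. Along a sequence $\theta\to0$,
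\begin{equation}\label{eq:toobig}
 h\le\ell,\qquad h/\ell^{4/3}\to\infty,\qquad\ell\to0 .
\end{equation}

We pass to subsequences freely. If the distance from $a$ to the ends of the domain, divided by $\ell$, tends to infinity, let $x_0=a$. Otherwise let $x_0$ be a fixed end of the domain with $|a-x_0|=O(\ell)$. The functions
\[
 \phi_\theta(X)=\frac{f(x_0+\ell X)-f(x_0)-f'(x_0)\ell X}{h}
\]
satisfy $|\phi_\theta'(X)-\phi_\theta'(X')|\le2\max(|X-X'|^{1/3},|X-X'|^\alpha)$. They converge in $C^1_{\rm loc}$ to a function $\phi$, defined on $\R$ in the first case and on a closed half-line ending at $0$ in the second.

We have $\phi'=O(|X|^{1/3})$ at infinity, and $\phi'$ changes by $1$ across the limit of the rescaled intervals $[a,b]$. In particular, $\phi$ is not a polynomial. Also, the arc over $[a,b]$ has excess at least $ch^2/\ell$, which is much larger than $\ell^2$. By Lemma \ref{lem:cut} its gap satisfies
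\begin{equation}\label{eq:biggap}
 |\delta|\ge c\,(h^2/\ell)^{m+2}.
\end{equation}

\subsection*{Rescaling the field}
By a translation and a shear, move the point of $\gamma$ over $x_0$ to the origin and make the $x$-axis tangent to the graph. Let $(x,y,z)$ now denote the end of the lift of the broken line $(0,0),(x,0),(x,y)$ which starts at height $z$. In these coordinates, which are smooth uniformly in $\theta$,
\[
 D=\{dz=A(x,y,z)\,dx\},\qquad A(x,0,z)=0 .
\]
The magnetic field is $B=\p_yA$. Since $(\p_y^iB)\p_z$ is a bracket of length $i+2$,
\begin{equation}\label{eq:vanish}
 \p_y^iB=0\ \text{ along }\gamma,\qquad0\le i<m .
\end{equation}

Let $N=2(m+2)$, and let $P_\theta(X,Y)$ be the Taylor polynomial of degree $N$ of $B(\ell X,hY,0)$. On bounded sets the remainder is $O(\ell^{N+1})$ in $C^m$. Put $\beta=\max(\|P_\theta\|,\ell^N)$, where the norm is the largest absolute value of a coefficient.

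On bounded sets $A(\ell X,hY,0)=O(\beta h)$. By Gronwall's inequality, $z=O(\beta h\ell)$ both along $\gamma$, for bounded $X$, and along the lifted chord. So \eqref{eq:biggap} gives
\begin{equation}\label{eq:bigfield}
 (h^2/\ell)^{m+2}\le C\beta h\ell .
\end{equation}
The left side is at least $\ell^N$, so eventually $\beta=\|P_\theta\|$, and $P_\theta/\beta$ converges to a nonzero polynomial $P$. Since $z=o(\beta)$, it follows from \eqref{eq:vanish} that
\[
 \p_Y^iP(X,\phi(X))=0,\qquad0\le i<m .
\]

\begin{lemma}\label{lem:small}
In this situation $\beta\le Ch^{2m}$.
\end{lemma}

\begin{proof}
The coefficient of $X^iY^j$ in $P_\theta$ is $O(\ell^ih^j)$. So if this monomial occurs in $P$, then $\beta\le C\ell^ih^j$. This proves the lemma when $\deg_YP\ge2m$.

Suppose $\deg_YP<2m$, and factor $P$ into irreducibles. For all but finitely many $X$, the distinct factors have simple and distinct roots in $Y$. Hence $\phi(X)$ is a root of a factor which involves $Y$ and occurs at least $m$ times. There is room for only one such factor, and it has the form $q(X)Y-p(X)$ with $p,q$ coprime. By continuity $q\phi=p$, so $q$ has no zero in the domain of $\phi$. Since $\phi$ is not a polynomial, $q$ is not constant. Moreover, $q^m$ divides the leading coefficient of $P$ as a polynomial in $Y$.

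If $\phi$ is defined on $\R$, then $\deg q\ge2$. So $P$ contains a monomial with $i\ge2m$ and $j\ge m$, and $\beta\le C\ell^{2m}h^m\le Ch^{2m}$ by \eqref{eq:toobig}.

If $\phi$ is defined on a half-line, then $x_0$ and the coordinates do not depend on $\theta$. The coefficient of $Y^j$ in $P_\theta$ is then $h^j\sum_ic_{ij}\ell^iX^i$ with fixed $c_{ij}$, and only its lowest term can survive in $P$. Thus $q$ divides a monomial. As $q(0)\ne0$, it is constant, so this case does not occur.
\end{proof}

Substituting Lemma \ref{lem:small} into \eqref{eq:bigfield} gives $h^3\le C\ell^{m+3}\le C\ell^4$. This contradicts \eqref{eq:toobig} and proves Theorem \ref{thm:three}. \qed

\section{A heuristic explanation of the exponent}\label{sec:heuristic}

Nothing in this section is used in the proofs. Consider the field
\[
 B=y^2-\vartheta^2(x^2+\ell^2).
\]
The upper branch of its zero set is a corner of small angle about $\vartheta$, rounded over a length $\ell$. Cutting the corner saves a length of order $\vartheta^2\ell$. The region cut off has area about $\vartheta\ell^2$, and the field there is about $\vartheta^2\ell^2$, so the flux is $\vartheta^3\ell^4$.

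At a simple zero of the field, pushing the curve sideways changes the flux with the same sign as the cut does. To undo the cut one inserts a loop, and a loop of size $r$ encloses a flux of order $r^3$. The repair thus costs $\vartheta\ell^{4/3}$, and the cut is profitable when $\vartheta\gg\ell^{1/3}$.

To show that this threshold is attained, we shall string infinitely many such corners along one curve. The difficulty is that a competitor can also collect flux of the opposite sign by diving below the other branch of the zero set. Most of the next section shows that this does not pay.

\section{Optimality of the exponent}\label{sec:example}

\subsection{The field}
Let $L_1=1/10$ and
\[
 \rho_j=e^{-1/L_j},\qquad\eps_j=e^{-1/\rho_j},\qquad L_{j+1}=e^{-1/\eps_j}.
\]
The $j$th {\it cell} is the interval $[L_j,3L_j]$, with coordinate $\xi=(x-2L_j)/L_j$. We omit the index when working in one cell. Fix smooth cutoffs $\chi_0,\chi_1$ with values in $[0,1]$. The first equals $1$ for $|\xi|\le1/4$ and is supported in $|\xi|<1/2$. The second equals $1$ for $|\xi|\le0.9$ and is supported in $|\xi|<1$. In each cell put
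\[
 \sigma=\sqrt{(\xi^2+\eps^6)(\xi^2+\eps^2)},\qquad
 f=\rho\chi_0(\sigma-\xi^2),\qquad u=2\rho\chi_1\sigma,\qquad v=2\rho\chi_1+f,
\]
and let $f=u=v=0$ elsewhere. These three functions are Lipschitz. With $e=y-f(x)$, define
\[
 B=e(e+u)(e+v),\qquad A=\int_0^yB\,dy .
\]

Where $|\xi|\le1/4$ we have $B=\big((y+\rho\xi^2)^2-\rho^2\sigma^2\big)(y+2\rho)$, and the square root has disappeared. Elsewhere in the cell the derivatives of $\sigma$ are bounded uniformly in $\eps$. Thus $B-y^3$ is a quadratic polynomial in $y$ whose coefficients have $n$th derivatives $O(\rho_jL_j^{-n})$ in the $j$th cell. Hence $A$ is smooth. Since $\p_y^3B=6$, the step is at most five.

Write $a=(\xi^2+\eps^6)^{1/2}$ and $b=(\xi^2+\eps^2)^{1/2}$. Then $\sigma\ge\max(\xi^2,\eps a)$, and
\begin{equation}\label{eq:sigma}
 0\le\sigma-\xi^2\le\eps^2,\qquad(\sigma-\xi^2)'=\frac{\xi(b-a)^2}{ab},\qquad0\le\sigma''\le4+\frac{\eps^7}{a^3}.
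\end{equation}
Using $b-a\le\eps^2/b$, we find that in each cell $|f'|\le C\rho\eps/L$ and
\begin{equation}\label{eq:cell}
 \int f'^2\,dx\le\frac{C\rho^2\eps^3}{L},\qquad
 \int\frac{f''^2}{uv}\,dx\le\frac{C}{L^3\eps^5},\qquad
 \int_{|\xi|\ge r}\frac{f''^2}{uv}\,dx\le\frac C{L^3}\Big(\frac1r+\frac{\eps^{13}}{r^6}\Big),
\end{equation}
the integrals being taken over the support of $f$.

By \eqref{eq:sigma}, $f'$ changes by at least $c\rho\eps/L$ between $\xi=0$ and $\xi=\eps^3$, that is, over a distance $L\eps^3$. So $f'$ is not $C^{0,\alpha}$ near $x=0$ for any $\alpha>1/3$. To prove Theorem \ref{thm:example}, it remains to show that {\it the lift of the graph of $f$ over $[-1,3L_n]$ is a minimizer for some $n$}.

\subsection{A model problem}
The proof will reduce to the following statement, in which length has become the Dirichlet integral.

\begin{lemma}\label{lem:model}
Let $p,q\ge0$ with $pq=0$, and let $S=\sqrt{(x^2+p^2)(1+q^2x^2)}$ and $F=S-qx^2$. Suppose $g$ is a function on $\R$ with $\int(g'^2+Sg^2)<\infty$, and
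\[
 \int\Big(Sg^2+\frac{g^3}3\Big)\le0,\qquad\int g'^2\le2\int gF'',
\]
where $F''$ is understood as a measure. Then $g=0$.
\end{lemma}

\begin{proof}
Note that $g\in H^1(\R)$. Suppose $g\ne0$.

{\it The case $q=0$.} There is a point $x_0$ with $g(x_0)\le-3S_0$, where $S_0=S(x_0)$. With $Q=\int g'^2>0$ we have $g(x)\le-3S_0+\sqrt{Q|x-x_0|}$. The measure $F''/2$ is a probability measure with $\int|x|F''/2=p$, and $p+|x_0|\le2S_0$. By Jensen's inequality,
\[
 Q\le2\int gF''\le4\big(-3S_0+\sqrt{2QS_0}\big)\le\tfrac23Q,
\]
a contradiction.

{\it The case $q>0$.} Here $p=0$, and by scaling we may take $q=1$. Then $F^2=x^2(1-2F)$ and $0\le F\le\min(|x|,1/2)$. Also $F'^2=\Pi(F)$, where
\[
 \Pi(y)=\frac{(1-2y)^3}{(1-y)^2},\qquad0\le y\le\tfrac12 .
\]
From $1-2y\le(1-y)^2$ we get $|\Pi'|\le4$ and $\sqrt\Pi\le1-2y$. Extend $\Pi$ by $1$ to the left and by $0$ to the right. The function $y=F+g$ tends to $1/2$ at infinity, and by hypothesis
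\begin{equation}\label{eq:dirichlet}
 \int y'^2\le\int F'^2=2\int_0^{1/2}\sqrt\Pi\le\frac12 .
\end{equation}

Put $U(x,y)=y^3/3+x^2(y^2-y)$ and $\mathcal V(x,y)=U(x,y)-U(x,F)$. Then
\[
 \mathcal V(x,y)=S(y-F)^2+\tfrac13(y-F)^3,
\]
which is at least $\frac23S(y-F)^2$ for $y\ge0$. Since $g\ne0$, it follows that $H=-\min y>0$. For $-H\le y\le0$ we have $\mathcal V(x,y)-\mathcal V(x,0)=U(x,y)\ge-(H^3/3-Hx^2)_+$. Consequently
\begin{equation}\label{eq:budget}
 \int\mathcal V(x,y_+)\,dx\le\frac{4H^4}{9\sqrt3}\le\frac{H^4}3 .
\end{equation}

By \eqref{eq:dirichlet}, $y\le0$ on an interval of length $8H^2$. Moreover $\mathcal V(x,0)\ge-U(x,\frac14)=\frac3{16}x^2-\frac1{192}$. So \eqref{eq:budget} gives $8H^6-H^2/24\le H^4/3$, which forces $H<1/3$.

Now let $d=(F-y_+)_+$, so that $d\le|x|$. By \eqref{eq:budget} and $S\ge x^2$ we have $\int x^2d^2\le H^4/2$. Splitting at $|x|=H$ and using the Cauchy--Schwarz inequality,
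\[
 \int d\le H^2+H^{3/2}<H .
\]
Finally, $y'^2\ge2\sqrt{\Pi(y)}\,|y'|-\Pi(y)$, with equality for $F$. Since $y$ crosses $(-H,1/2)$ at least twice,
\[
 \int y'^2-\int F'^2\ge4H-\int\big(\Pi(y)-\Pi(F)\big)\ge4H-4\int d>0 .
\]
This contradicts \eqref{eq:dirichlet}.
\end{proof}

\subsection{Estimates for a competitor}
Suppose that for every $n$ the lifted graph over $[-1,3L_n]$ has a shorter competitor. Its projection $(x(t),y(t))$ is a unit-speed curve with the same ends as the graph, and
\begin{equation}\label{eq:constraint}
 \int V\,dx=0,\qquad\text{where}\quad V=A(x,y)-A(x,f(x))=e^2\Big(\frac{uv}2+\frac{u+v}3\,e+\frac{e^2}4\Big).
\end{equation}
From now on constants are independent of $n$, and $o(\cdot)$ refers to $n\to\infty$. Being shorter than the graph, the competitor stays in $\{x\le4L_n\}$. So it meets only the cells $i\ge n$, and $f'=o(1)$ along it.

\vskip 0.1in
\noindent{\bf Length.} Let $\mathbf t(x)$ be the unit tangent of the graph, and $\tau=f'/\sqrt{1+f'^2}$ its second component. Set
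\[
 E=\int\big(1-\mathbf t\cdot(\dot x,\dot y)\big)\,dt=\frac12\int|(\dot x,\dot y)-\mathbf t|^2\,dt .
\]
The length of the competitor minus that of the graph is $E+\int\tau(x)\,de$. Also $\dot e=(-f',1)\cdot((\dot x,\dot y)-\mathbf t)$. Therefore
\begin{equation}\label{eq:E}
 0<E<-\int\tau(x)\,de,\qquad\int\dot e^2\,dt\le(2+o(1))E .
\end{equation}

Let $x^*(t)=\max_{[0,t]}x$ and $Z=\{t:\dot x^*<1/2\}$. The set $\{\dot x<1/2\}$ has measure $O(E)$. It occupies at least a third of each component of $\{x<x^*\}$, because $\int\dot x\le0$ there. Hence $|Z|\le CE$, and replacing $x$ by $x^*$ in \eqref{eq:E} makes an error $o(E)$.

Let $\tau_i$ be the part of $\tau$ supported in the $i$th cell, and define the gain in that cell by
\[
 G_i=-\int\tau_i(x^*)\,de=\int e\,\tau_i'(x^*)\,dx^* .
\]
Then $\sum G_i\ge(1-o(1))E$. If $G$ is the total gain in a union $\Omega$ of cells, the Cauchy--Schwarz inequality applied to these two expressions gives
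\begin{equation}\label{eq:gain}
 G^2\le CE\int_\Omega f'^2\,dx+o(E^2),\qquad G^2\le I\int_\Omega\frac{f''^2}{uv}\,dx,
\end{equation}
where
\[
 I=\int W\,dt,\qquad W=e^2(u+|e|)(v+|e|).
\]
The second bound also applies to the part of $\int e\,\tau_i'(x^*)\,dx^*$ over any subset of a cell.

\vskip 0.1in
\noindent{\bf Flux.} Clearly $|V|\le W$. Call the set $\{|\xi|\le0.8,\ u\le|e|\le3v\}$ the {\it well} of a cell. Outside the wells, $V\ge cW$. For $|e|\le u$ and for $|e|\ge3v$ this follows from $u\le1.1v$. For $|\xi|\ge0.8$ we have $0.64v\le u\le1.1v$, and the last factor in \eqref{eq:constraint} is positive definite whenever $1/2<u/v<2$.

Let $N_i$ be the integral of $W$ over the times outside $Z$ spent in the $i$th well. By \eqref{eq:constraint},
\[
 I\le C\Big(\sum N_i+\int_ZW\,dt\Big).
\]
On bounded sets $|\nabla W|\le C\sqrt W$. So $\sqrt W$ is Lipschitz along the competitor and vanishes at its ends, whence $\max W\le CI^{2/3}$. It follows that
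\begin{equation}\label{eq:I}
 \int_ZW\,dt\le CEI^{2/3},\qquad I\le C\Big(\sum N_i+E^3\Big).
\end{equation}

\begin{lemma}\label{lem:well}
Let $\Phi_i=L_i^5E^4/(\rho_i^4\eps_i^5)$. For $0<\delta<1$,
\[
 N_i\le\delta I+C\min\big(\delta^{-6}L_i^3E^2,\ \delta^{-12}\Phi_i\big).
\]
\end{lemma}

\begin{proof}
Assume the competitor enters the well. Let $\rho h$ be the largest value of $|e|$ it attains there, and let $\hat E=EL/\rho^2$. Then $h\le7$. Whenever the competitor is in the well, $W\le C\rho^4h^3$ and $\sigma\le h$, so $|\xi|\le w:=\min(\sqrt h,h/\eps)$. Since $x=x^*$ and $\dot x^*\ge1/2$ outside $Z$,
\begin{equation}\label{eq:Nupper}
 N_i\le C\rho^4Lh^3w .
\end{equation}

By \eqref{eq:E}, it takes $|e|$ a time at least $cLh^2/\hat E$ to fall from $\rho h$ to $\rho h/2$. Throughout this time $W\ge c\rho^4h^4$. During the first $L/10$ of it we have $v\ge2\rho$, and so $W\ge c\rho^4h^3$. Thus
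\begin{equation}\label{eq:Ilower}
 I\ge c\rho^4L\,h^6/\hat E,\qquad I\ge c\rho^4L\,h^3\min(1,h^2/\hat E).
\end{equation}

Suppose $N_i>\delta I$. By the second inequality, either $w\ge c\delta h^2/\hat E$ or $w\ge c\delta$. In the latter case $h\ge c\delta^2$, and the first inequality gives $w\ge c\delta^3h^2/\hat E$. In both cases
\[
 \max(h^{3/2},\eps h)=h^2/w\le C\delta^{-3}\hat E .
\]
Substituting into \eqref{eq:Nupper}, once with $w\le3$ and once with $w\le h/\eps$, gives the two bounds.
\end{proof}

\subsection{Locating the gain}
The first bound in \eqref{eq:gain}, applied to all cells $i\ge n$, gives $E\le C\eps_n^3$. So for large $n$ there is $j\ge n$ with
\[
 \eps_{j+1}^2<E\le\eps_j^2 .
\]
For $i\ne j$ apply Lemma \ref{lem:well} with $\delta=L_i^{1/3}$. The minimum there is at most $L_iE^2$ if $i>j$, and at most $L_iE^3$ if $i<j$. Hence
\begin{equation}\label{eq:others}
 \sum_{i\ne j}N_i\le o(1)I+C(E^3+L_{j+1}E^2).
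\end{equation}
From here on, symbols without an index refer to the $j$th cell. Applying the lemma to that cell with a small fixed $\delta$, we obtain from \eqref{eq:I}
\begin{equation}\label{eq:Ifinal}
 I\le CL^3E^2,\qquad I\le C(\Phi+E^3+L_{j+1}E^2).
\end{equation}

We now use \eqref{eq:cell} in \eqref{eq:gain}. The squared gain of the cells $i>j$ is at most $CE\eps_{j+1}^3+o(E^2)$. That of the cells $i<j$ is at most $CL^3E^2\eps_{j-1}^{-6}$. Both are $o(E^2)$, so
\begin{equation}\label{eq:Gj}
 G_j\ge(1-o(1))E .
\end{equation}

Define $\lambda$ by $E=\rho^2\eps^2\lambda/L$, so that $\Phi=\rho^4L\eps^3\lambda^4=L^3E^2\lambda^2/\eps$. In view of \eqref{eq:Gj}, the two bounds \eqref{eq:gain} for the $j$th cell give
\[
 \lambda\le C\eps,\qquad1\le C\Big(\frac{\lambda^2}{\eps^6}+\frac{\rho^2}{L^4}\,\frac\lambda{\eps^3}\Big)+o(1).
\]
Thus $c\eps^3\le\lambda\le C\eps$. It follows that $E^3+L_{j+1}E^2=o(\Phi)$. By \eqref{eq:I}, \eqref{eq:others} and \eqref{eq:Ifinal},
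\begin{equation}\label{eq:negligible}
 I\le C\Phi,\qquad\sum_{i\ne j}N_i+\int_ZW\,dt=o(\Phi).
\end{equation}
The second inequality of \eqref{eq:Ilower} now gives $h\le C\eps\lambda$. So the competitor can visit the $j$th well only where $|\xi|\le C\lambda$.

\subsection{Passing to the limit}
Along a subsequence, $\eps^3/\lambda\to p$ and $\lambda/\eps\to q$, with $pq=0$. Use the variable $X=\xi/\lambda$. Measure $e$ and $f$ in units of $\rho\eps\lambda$. Measure time in units of $L\lambda$, starting from the first moment at which $X=0$. Then $\sigma/(\eps\lambda)$ and the rescaled $f$ converge to the functions $S$ and $F$ of Lemma \ref{lem:model}.

Since $E=o(L\lambda)$, the rescaled $x$ and $x^*$ converge to the identity in $W^{1,1}_{\rm loc}$. By \eqref{eq:E} the rescaled $e$ has Dirichlet integral at most $2+o(1)$, and it is locally bounded because $I\le C\Phi$. So a subsequence converges locally uniformly to a function $g$ with
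\[
 \int g'^2\le2 .
\]
In units of $\Phi/(L\lambda)$, the functions $V$ and $W$ converge locally uniformly to $2(Sg^2+g^3/3)$ and $2g^2(2S+|g|)$. In particular $\int Sg^2<\infty$.

Fix a large $R$. Outside the rescaled time interval $[-R,R]$, the integrand $V\dot x$ can be negative only on $Z$ and in the wells $i\ne j$. By \eqref{eq:constraint} and \eqref{eq:negligible}, $\int_{-R}^R(Sg^2+g^3/3)\le0$. Letting $R\to\infty$,
\[
 \int\Big(Sg^2+\frac{g^3}3\Big)\le0 .
\]

It remains to pass to the limit in $G_j/E$. The functions $L\tau/(\rho\eps)$ converge to $F'$ for $X\ne0$, and by \eqref{eq:sigma} their variation is bounded on bounded sets. So the part of $G_j/E$ coming from $|X|\le R$ tends to $\int_{-R}^RgF''$. By \eqref{eq:gain} and the last bound in \eqref{eq:cell}, the square of the remaining part is at most
\[
 \frac{C\lambda^2}\eps\Big(\frac1{R\lambda}+\frac{\eps^{13}}{R^6\lambda^6}\Big)\le\frac CR .
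\]
Hence \eqref{eq:Gj} gives $\int gF''\ge1$. Thus $g\ne0$ and $\int g'^2\le2\int gF''$, contradicting Lemma \ref{lem:model}. This completes the proof of Theorem \ref{thm:example}. \qed

\end{document}
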